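\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{A natural boundary for the spectral zeta function\\ of Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the maximal domain of continuation of the spectral zeta function of Liouville Brownian motion in a bounded Lipschitz domain. For every $\gamma\in(0,2)$, it almost surely extends meromorphically to $\Re s>1/2$, with a single pole at $s=1$, and the line $\Re s=1/2$ is a natural boundary. In particular, the determinant of the Liouville Laplacian cannot be defined by analytic continuation.
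\end{abstract}

\noindent{\footnotesize{\bf Key words or phrases:} Liouville quantum gravity, spectral zeta function, natural boundary, Brownian loops, Gaussian multiplicative chaos.}

\section{Introduction}

Fix $\gamma\in(0,2)$, a bounded domain $D\subset\R^2$ and a Gaussian free field $h$. Liouville quantum gravity (LQG) is the geometry of the formal tensor
\begin{equation}\label{tensor}
e^{\gamma h(x)}dx^2.
\end{equation}
Its area form $M$ is a Gaussian multiplicative chaos \cite{Kah}, and its diffusion is Liouville Brownian motion \cite{GRV,B15}. When this diffusion is killed on leaving $D$, minus its generator has discrete spectrum $0<\lambda_1\le\lambda_2\le\cdots$ (see \cite{AK}, and \cite{MRVZ} for the torus). One may therefore form the spectral zeta function
\begin{equation}\label{zeta}
\zeta(s)=\sum_{k\ge1}\lambda_k^{-s}=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\sum_{k\ge1}e^{-t\lambda_k}\,dt .
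\end{equation}

On a smooth compact surface, $\zeta$ continues meromorphically to the whole plane \cite{MP}. Its poles encode the heat coefficients, and $e^{-\zeta'(0)}$ is the determinant of the Laplacian \cite{RS}. This determinant is basic to LQG, since it is through it that matter fields act on the metric in Polyakov's theory \cite{Pol}. The mathematical treatments \cite{APPS,Det} use determinants of regularised metrics, and they ask for a version built on Liouville Brownian motion itself. The first question is then whether the classical definition survives: how far can \eqref{zeta} be continued for the rough metric \eqref{tensor}?

The closest earlier result is the Weyl law of Berestycki and Wong \cite{BW}; see also the survey \cite{B25}. They prove that, in probability,
\begin{equation}\label{weyl}
\frac{\#\{k:\lambda_k\le\lambda\}}{\lambda}\longrightarrow c_\gamma M(D),\qquad c_\gamma=\frac1{\pi(2-\gamma^2/2)} .
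\end{equation}
This concerns the behaviour of $\zeta$ near $s=1$. To our knowledge, neither a continuation to the left of $\Re s=1$ nor an obstruction to one has appeared in the literature.

Here is a heuristic for what to expect. Cut $D$ into about $1/t$ cells of quantum area $t$. The randomness of the field at the scale of a cell changes $\zeta(s)$ by $t^s$ times a centred random variable. If these variables were independent, their total effect would have size $t^{\Re s-1/2}$. Summing over dyadic $t$ should thus work exactly when $\Re s>1/2$, whatever the value of $\gamma$. Our main result, stated precisely as Theorem \ref{T}, confirms this.

\begin{theorem}\label{T:intro}
Almost surely, $\zeta$ extends meromorphically to $\{\Re s>1/2\}$, and it does not extend meromorphically to a neighbourhood of any point of the line $\Re s=1/2$.
\end{theorem}

Natural boundaries are classical for random series with independent terms \cite{KahB}. For random self-similar fractals, continuation of zeta functions and fluctuations of the spectrum are studied in \cite{HL,CCH}. Our difficulty is that $\zeta$ is not a sum of independent terms, and that a hypothetical continuation comes with no formula and no moments.

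We start from the Brownian bridge decomposition of the Mellin transform of the heat kernel \cite{RV,BGRV}. It expresses $\Gamma(s)\zeta(s)$ as the integral of (quantum duration)$^s$ against the Brownian loop measure, as in \cite{APPS} for smooth surfaces. We then perturb the field, without changing its law, on two disjoint families of small discs, and take the mixed second difference. Only loops meeting both families contribute. The difference is therefore an explicit convergent integral even when $\Re s<1/2$. A continuation would force it to tend to zero as the discs shrink, and we show that it does not.

\begin{remark}
Almost surely, $\zeta'(0)$ is undefined. Moreover, almost surely there is no $\alpha<1/2$ and no finite sum $P(t)=\sum c_jt^{-a_j}(\log t)^{k_j}$, even with random complex $c_j,a_j$, such that $\sum_ke^{-t\lambda_k}=P(t)+O(t^{-\alpha})$ as $t\to0$. Indeed, \eqref{zeta} would then continue $\zeta$ to $\Re s>\alpha$.
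\end{remark}

\begin{remark}
The theorem concerns one sample of the surface. It does not decide whether reweighting the law of the surface by a truncated loop mass changes the central charge, which is \cite[Question 7.3]{APPS}.
\end{remark}

\section{Setup}

Throughout, $D$ is a bounded Lipschitz domain. By scaling we assume that its diameter is at most $1$. We write $\sigma=\Re s$ and $d(x)=\operatorname{dist}(x,\partial D)$. The main text deals with the whole plane field, and the appendix with the zero boundary field.

\subsection{Free field}

Fix a smooth radial $\varphi\ge0$ supported in $B(0,1/2)$ with $\int\varphi^2=1$, and put $k=\varphi*\varphi$. Let $W$ be a white noise on $\R^2\times(0,\infty)$ and set
\[
X_{a,b}(x)=\int_a^b\!\!\int_{\R^2}\varphi\Big(\frac{x-y}{v}\Big)v^{-3/2}\,W(dy,dv),\qquad
\E[X_{a,b}(x)X_{a,b}(x')]=\int_a^bk\Big(\frac{x-x'}v\Big)\frac{dv}v .
\]
The difference $Y=X_{1,\infty}-X_{1,\infty}(0)$ is a well defined smooth function, independent of $X_{0,1}$. On test functions of mean zero, $h=X_{0,1}+Y$ has covariance $-\log|x-x'|$, so it is a whole plane free field. Adding a constant $c$ to $h$ multiplies $\zeta(s)$ by $e^{\gamma cs}$, so the normalisation plays no role.

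We condition on $Y$ and cut it off away from $\overline D$. Thus, until the appendix, $Y$ is a deterministic smooth function with compact support. Let $\cF_r$ be generated by $W$ on $\R^2\times(r,1]$.

\subsection{Liouville measure and spectrum}

For $0<r\le1$ put
\[
\rho_r(x)=r^{\gamma^2/2}e^{\gamma Y(x)+\gamma X_{r,1}(x)},\qquad m_r(x)=r^2\rho_r(x).
\]
The Liouville measure is the martingale limit $M=\lim_{r\to0}\rho_r\,dx$. We have
\[
\E[m_r(x)^s]=e^{\gamma sY(x)}r^{\xi(s)},\qquad \xi(s)=\Big(2+\frac{\gamma^2}2\Big)s-\frac{\gamma^2}2s^2 .
\]
Set $p_0=\min(2,4/\gamma^2)>1$. The function $\xi$ is concave and increasing on $[0,1]$. The roots of $\xi(s)=2$ are $1$ and $4/\gamma^2$, so $\xi>2$ on $(1,p_0)$.

The Dirichlet form of killed Liouville Brownian motion is the closure of $\frac12\int|\nabla u|^2$, $u\in C_c^\infty(D)$, in $L^2(D,M)$ \cite{GRV2,AK}. Hence the numbers $1/\lambda_k$ are the nonzero eigenvalues of the operator $\mathsf G_M$ on $(H^1_0(D),\frac12\int|\nabla u|^2)$ whose quadratic form is $\int u^2dM$.

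\subsection{Brownian loops}

Let $P_u^x$ be the law of the Brownian bridge from $x$ to $x$ with duration $u$. The rooted loop measure \cite{LW} is $\Lambda=dx\,\frac{du}{2\pi u^2}\,P_u^x$. It is convenient to index loops by radius rather than duration.

Let $\bb$ have law $P^0_1$ and let $\|\bb\|=\sup|\bb_t|$. The loop $\beta_t=\|\bb\|^{-1}\bb_{\|\bb\|^2t}$ has duration $T=\|\bb\|^{-2}$. Let $\nu$ be the finite measure obtained by weighting its law by $\|\bb\|^2/\pi$, so that $\int T\,d\nu=1/\pi$. The substitution $r=\|\bb\|\sqrt u$ gives
\begin{equation}\label{loop}
\Lambda(d\omega)=dx\,\frac{dr}{r^3}\,\nu(d\beta),\qquad \omega_t=x+r\beta_{t/r^2}.
\end{equation}
The loop $\omega=\omega_{x,r,\beta}$ lies in $\overline B(x,r)$. Let $\Lambda_D$ be the restriction of $\Lambda$ to loops contained in $D$. These have $r\le1$.

The quantum clock of $\omega$ is the martingale limit $F(dt)=\lim_{\eps\to0}\rho_\eps(\omega_t)\,dt$, and $F=F(\omega)$ denotes its total mass. We write $F_0$ for this quantity when $Y=0$.

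\subsection{Main theorem}

\begin{theorem}\label{T}
Let $\gamma\in(0,2)$ and let $h$ be either a whole plane free field or a zero boundary free field in $D$. Almost surely:
\begin{enumerate}
\item[(i)] the series \eqref{zeta} converges for $\sigma>1$ and extends meromorphically to $\sigma>1/2$, where its only pole is a simple pole at $s=1$ with residue $c_\gamma M(D)$;
\item[(ii)] no point of the line $\sigma=1/2$ has a neighbourhood to which $\zeta$ extends meromorphically.
\end{enumerate}
\end{theorem}

By absolute continuity, the theorem also holds for the massive free field and for the zero boundary field of a domain containing $\overline D$. The residue agrees with \eqref{weyl}, which is not used in the proof.

\section{Proof of the main theorem}

The letters $C,c$ denote positive constants whose values may vary. They are locally uniform in the exponents and never depend on $x$, $r$ or $\eps$. In Sections \ref{s:mom}--\ref{s:cont}, $Y$ enters the upper bounds only through a factor $e^{C\|Y\|_{C^1}}$.

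\subsection{Background on chaos moments}\label{s:mom}

Put $\Omega_r(x)=\gamma r\sup_{B(x,12r)}|\nabla(Y+X_{r,1})|$, so that
\begin{equation}\label{osc}
\Big|\log\frac{\rho_r(y)}{\rho_r(x)}\Big|\le\frac{|y-x|}r\,\Omega_r(x)\qquad\text{for }|y-x|\le12r .
\end{equation}
The derivatives of order $1,2,3$ of the stationary Gaussian field $X_{r,1}(x+r\,\cdot)$ have variances bounded uniformly in $r$. By Sobolev embedding and Gaussian concentration, $\Omega_r(x)$ has uniform Gaussian tails. Weighting by $m_r(x)^v$ shifts $X_{r,1}$ by a deterministic function with gradient at most $C/r$. Hence, for real $v$ and $L$,
\begin{equation}\label{oscmom}
\E\big[m_r(x)^ve^{L\Omega_r(x)}\big]\le Cr^{\xi(v)} .
\end{equation}

Next let $(U_Q)$ be random variables indexed by the dyadic squares of side $\eps$. Suppose that $\E[U_Q|\cF_\eps]=0$, and that $U_Q$ is determined by $\cF_\eps$ and by $W$ on $\{y:\operatorname{dist}(y,Q)\le2\eps\}\times(0,\eps]$. The squares split into a bounded number of classes, within which the $U_Q$ are conditionally independent. The von Bahr--Esseen inequality \cite{vBE} then gives
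\begin{equation}\label{vbe}
\E\Big|\sum_QU_Q\Big|^p\le C\sum_Q\E|U_Q|^p,\qquad 1\le p\le2 .
\end{equation}
For example, let $\ell$ be a finite measure on $\R^2$, let $0\le\gamma'\le\gamma$, and set $\ell_n=\int2^{-n\gamma'^2/2}e^{\gamma'X_{2^{-n},1}}d\ell$. Then \eqref{vbe} and Minkowski's inequality yield
\begin{equation}\label{incr}
\E|\ell_{n+1}-\ell_n|^p\le C\,2^{n\gamma^2p(p-1)/2}\sum_{Q\text{ of side }2^{-n}}\ell(Q)^p .
\end{equation}

\begin{lemma}\label{L:mom}
For $\Lambda$-almost every loop, the martingale defining $F$ converges in $L^1(\Pb)$. For every real $v<p_0$ and $r\le1$,
\[
\int\E\big[F(\omega_{x,r,\beta})^v\big]\,\nu(d\beta)\le Cr^{\xi(v)} .
\]
\end{lemma}

\begin{proof}
We first show that $F_0(\bb)^v$ is integrable over both $\bb$ and $W$.

Let $1<p<p_0$ and let $\ell$ be the occupation measure of $\bb$. By Jensen's inequality, the mean of $\sum_Q\ell(Q)^p$ is at most
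\[
\Big(\iint P^0_1\big(|\bb_t-\bb_{t'}|\le2^{1-n}\big)dt\,dt'\Big)^{p-1}\le\big(C(n+1)4^{-n}\big)^{p-1}.
\]
Since $\gamma^2p<4$, the mean of the right side of \eqref{incr} decays geometrically. This gives the positive moments. It also gives the first assertion, because geometric decay of that right side is preserved by translating and dilating the path.

For negative moments we use \cite[Proposition 2.12]{GRV}. It implies that, for the massive free field and each $v<0$, the quantum time taken by Brownian motion to leave $B(0,r)$ has annealed $v$-th moment at most $Cr^{-C}$, for $r\le1$. The covariance of $X_{0,1}$ differs from the massive one by a bounded function, so Kahane's convexity inequality \cite{Kah} transfers this bound to $X_{0,1}$. Brownian motion stays in $B(0,r)$ until time $1/2$ with probability at most $Ce^{-c/r^2}$. Summing over dyadic $r$ and using Cauchy--Schwarz, we find that the clock at time $1/2$ has all negative moments. So does $F_0(\bb)$, since on $[0,1/2]$ the bridge has density at most $2$ with respect to Brownian motion.

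The covariances of $X_{0,1}$ and $X_{0,1}(\cdot/\|\bb\|)$ differ by at most $|\log\|\bb\||$. For $v\notin[0,1]$, Kahane's inequality therefore gives
\[
\E F_0(\beta)^v\le\max(\|\bb\|,\|\bb\|^{-1})^C\,\E F_0(\bb)^v .
\]
Both $\|\bb\|$ and its inverse have all moments. By H\"older's inequality, $\int\E F_0(\beta)^vd\nu<\infty$ for all $v<p_0$.

Finally, by \eqref{osc} and scaling, $F(\omega_{x,r,\beta})$ lies between $e^{\pm\Omega_r(x)}m_r(x)\widehat F$. Here $\widehat F$ is independent of $\cF_r$ and has the law of $F_0(\beta)$. We conclude with \eqref{oscmom}.
\end{proof}

\subsection{Bridge decomposition of the zeta function}\label{s:bridge}

\begin{proposition}\label{P:loop}
Almost surely, for $1<\sigma<p_0$,
\begin{equation}\label{Z}
\Gamma(s)\zeta(s)=\cZ(s):=\int F(\omega)^s\,\Lambda_D(d\omega),
\end{equation}
and both sides converge absolutely.
\end{proposition}

\begin{proof}
Let $s\in(1,p_0)$ be real. First replace $M$ by $\rho\,dx$, with $\rho$ continuous and positive on $\overline D$. Let $p^\rho_t$ be the killed heat kernel with respect to $\rho\,dx$, and let $F_\rho=\int\rho(\omega_t)dt$. The bridge decomposition of \cite{RV,BGRV} reads, for $f\ge0$,
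\[
\int_0^\infty f(t)p^\rho_t(x,x)\,dt=\int_0^\infty E^x_u\big[f(F_\rho)\ind_{\omega\subset D}\big]\frac{du}{2\pi u}.
\]
For such $\rho$ this is elementary. When $f(t)=te^{-\alpha t}$, both sides are the diagonal value of $-\partial_\alpha$ of the Green function of $-\frac12\Delta+\alpha\rho$, by the Feynman--Kac formula. Uniqueness of Laplace transforms gives the general case.

Take $f(t)=t^{s-1}$ and integrate against $\rho(x)dx$. The measure $dx\,P^x_u$ is invariant under cyclic time shifts, so $\rho(\omega_0)$ may be replaced by $F_\rho/u$. We get
\[
\Gamma(s)\operatorname{Tr}\mathsf G_\rho^s=\int F_\rho^s\,d\Lambda_D .
\]

Now take $\rho=\rho_\eps$ with $\eps=2^{-n}\to0$. By Lemma \ref{L:mom},
\[
\E\int F^sd\Lambda_D\le C\int_0^1r^{\xi(s)-3}dr<\infty .
\]
Hence $F_{\rho_\eps}=\E[F|\cF_\eps]$ converges to $F$ in $L^s(\Lambda_D\otimes\Pb)$. Also $\mathsf G_{\rho_\eps}$ is an $L^s$-bounded martingale in the Schatten class of order $s$, which is reflexive. It therefore converges almost surely in that class. Testing on $C_c^\infty(D)$ identifies the limit as $\mathsf G_M$. This proves \eqref{Z} for rational $s$, and both sides are holomorphic.
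\end{proof}

\subsection{Continuation up to the line $\sigma=1/2$}\label{s:cont}

Let $\cS=\{1/2<\sigma<p_0\}$. On this strip, $\xi(\sigma)\ge\xi_*:=\xi(1/2)=1+\gamma^2/8$. Note that $1<\xi_*<2$. For $x\in D$, $\eps\le1$ and $1<\sigma<p_0$, define
\[
R_\eps(x,s)=\int_0^\eps\frac{dr}{r^3}\int\ind_{\omega\subset D}\,\E[F(\omega)^s|\cF_\eps]\,\nu(d\beta),\qquad
A(s)=\int_0^1\frac{dr}{r^3}\int\E[F_0(\omega_{0,r,\beta})^s]\,\nu(d\beta).
\]
We first continue these two functions.

Freeze the coarse field at the root of the loop, by setting
\[
\widetilde F=\int\frac{\rho_\eps(x)}{\rho_\eps(\omega_t)}F(dt).
\]
Given $\cF_\eps$, the ratio $\widetilde F/m_\eps(x)$ has the law of $F_0(\omega_{0,r/\eps,\beta})$. Therefore
\begin{equation}\label{RH}
R_\eps(x,s)=\eps^{-2}m_\eps(x)^sA(s)+H_\eps(x,s),
\end{equation}
where
\[
H_\eps(x,s)=\int_0^\eps\frac{dr}{r^3}\int\E\big[\ind_{\omega\subset D}F^s-\widetilde F^s\big|\cF_\eps\big]d\nu .
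\]
By \eqref{osc},
\[
|\ind_{\omega\subset D}F^s-\widetilde F^s|\le\widetilde F^\sigma\Big(C\frac r\eps e^{C\Omega_\eps(x)}+\ind_{r\ge d(x)}\Big).
\]
By Lemma \ref{L:mom}, $\int\E[\widetilde F^\sigma|\cF_\eps]d\nu\le Cm_\eps(x)^\sigma(r/\eps)^{\xi_*}$. Since $\xi_*>1$, the function $H_\eps(x,\cdot)$ is holomorphic in $\cS$, and
\begin{equation}\label{Hbound}
|H_\eps(x,s)|\le C\eps^{-2}m_\eps(x)^\sigma e^{C\Omega_\eps(x)}w_\eps(x),\qquad w_\eps(x)=1+\Big(\frac\eps{d(x)}\Big)^{2-\xi_*}.
\end{equation}

Apply the same computation with $Y=0$, $x=0$ and $\R^2$ in place of $D$, and take expectations. This gives
\[
\big(1-\eps^{\xi(s)-2}\big)A(s)=\int_\eps^1\frac{dr}{r^3}\int\E[F_0^s]\,d\nu+\E H_\eps(0,s).
\]
The right side is holomorphic in $\cS$. At $s=1$ it equals $\pi^{-1}\log(1/\eps)$, because $\E F_0=\E\widetilde F=r^2T$. Now $\eps\in(0,1)$ is arbitrary, and $\xi(s)-2$ vanishes in $\cS$ only at $s=1$. Thus $A$ is meromorphic in $\cS$, with a single simple pole at $1$ of residue $1/(\pi\xi'(1))=c_\gamma$. Formula \eqref{RH} now defines $R_\eps(x,s)$ on $\cS$.

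For dyadic $\eps$ put
\[
\Delta_\eps(x,s)=\int_{\eps/2}^\eps\frac{dr}{r^3}\int\ind_{\omega\subset D}F^s\,d\nu+R_{\eps/2}(x,s)-R_\eps(x,s).
\]
We have $\E[\Delta_\eps(x,s)|\cF_\eps]=0$ for $\sigma>1$, and hence on $\cS\setminus\{1\}$ by analyticity. Moreover $\Delta_\eps(x,s)$ is determined by $\cF_\eps$ and by $W$ on $B(x,2\eps)\times(0,\eps]$.

Near any point of $\cS$ we can fix $p\in[1,2]$ with $1<p\sigma<p_0$. This is the step that needs $\sigma>1/2$. Lemma \ref{L:mom}, \eqref{oscmom}, \eqref{RH} and \eqref{Hbound} give
\[
\|(s-1)\Delta_\eps(x,s)\|_{L^p(\Pb)}\le C\eps^{-2+\xi(p\sigma)/p}\,w_\eps(x).
\]
As $D$ is Lipschitz and $2-\xi_*<1$, we have $\int_{Q\cap D}w_\eps\le C\eps^2$ for each square $Q$ of side $\eps$. So \eqref{vbe} yields
\[
\E\Big|(s-1)\int_D\Delta_\eps(x,s)\,dx\Big|^p\le C\eps^{\xi(p\sigma)-2},
\]
and the exponent is positive. By the mean value inequality for holomorphic functions, the series
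\begin{equation}\label{series}
(s-1)\int_DR_1(x,s)\,dx+\sum_{n\ge0}(s-1)\int_D\Delta_{2^{-n}}(x,s)\,dx
\end{equation}
almost surely converges locally uniformly in $\cS$. Its supremum on any compact subset has expectation at most $C$.

The partial sums of \eqref{series} are $(s-1)\big(\int_{r>\eps}F^sd\Lambda_D+\int_DR_\eps\,dx\big)$. For $\sigma>1$ they tend to $(s-1)\cZ(s)$, since $\E|R_\eps|\le C\eps^{\xi(\sigma)-2}$. At $s=1$ they equal $c_\gamma\int_D\rho_\eps$, which tends to $c_\gamma M(D)$. This proves Theorem \ref{T}(i) for the whole plane field. \qed

\subsection{The natural boundary}

Theorem \ref{T}(ii) for the whole plane field is the case $\cY=0$ of the following statement. The extra term is needed in the appendix.

\begin{proposition}\label{P:nb}
Let $S_0\subset D$ be a closed square. Let $\cY$ be a random holomorphic function on $\{1/2<\sigma<1\}$, determined by $X_{0,1}$ outside a neighbourhood of $S_0$. Almost surely, $\cZ+\cY$ does not extend meromorphically to a neighbourhood of any point of the line $\sigma=1/2$.
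\end{proposition}

We argue by contradiction. Poles are isolated, and there are countably many discs with rational centre and radius. So there is a deterministic disc $B_*\subset\{1/4<\sigma<1\}$, centred to the right of the line and crossing it, such that
\[
\cE=\{\text{the Taylor series of $\cZ+\cY$ at the centre of $B_*$ converges in $B_*$}\}
\]
has positive probability. Let $G$ be the sum of this series on $\cE$, and let $G=0$ otherwise. Both $\ind_\cE$ and $G$ are measurable functions of $W$.

\subsubsection*{Choice of parameters}

Fix $\eta>0$ with $\xi(1+\eta)>2$, and put $c_0=(\xi(1+\eta)-2)/(1+\eta)$. By concavity,
\begin{equation}\label{eta}
\xi(q+\eta)-\xi(q)\ge(1+\eta)c_0\qquad\text{for }0\le q\le1 .
\end{equation}
Pick $s_0\in B_*$ with real part $\sigma_0<1/2$. Since $\xi(2\sigma_0)<2$, we can choose $\kappa>0$ with $\xi(2\sigma_0)<2-2\kappa$ and $\gamma^2<4-4\kappa$. Then choose a disc $V\Subset B_*$ of centre $s_0$ and radius $\delta$. We take $\delta$ so small that $\sigma_\pm=\sigma_0\pm\delta$ satisfy
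\begin{equation}\label{param}
\sigma_+<\tfrac12,\qquad \xi(2\sigma_+)<2-2\kappa,\qquad \xi(2\sigma_+)-\xi(2\sigma_-)<\kappa c_0(1-2\sigma_+).
\end{equation}
From now on $\|\cdot\|$ is the norm of $L^2(V)$.

For small dyadic $\eps$ put $K=\eps^{-\kappa}$. Let $z_1,\dots,z_N$ be the points of $S_0\cap10K\eps\mathbb Z^2$, and let $z_i'=z_i+(3\eps,0)$. Write $B_i=B(z_i,\eps)$ and $B_i'=B(z_i',\eps)$. Since $N$ is of order $\eps^{-2+2\kappa}$, \eqref{param} gives
\[
v_\eps:=N\eps^{\xi(2\sigma_+)}\longrightarrow\infty .
\]

\subsubsection*{A mixed difference}

Fix a smooth $f\ge0$ supported in $B(0,1/2)\times[1/2,1]$ with $\int f^2=1$. Set
\[
f_z(y,v)=\eps^{-3/2}f\big((y-z)/\eps,v/\eps\big),\qquad g_z=W(f_z).
\]
The variables $g_{z_i},g_{z_i'}$ are independent standard Gaussians. The \emph{flip at $z$} is the map $W\mapsto W-2g_zf_z$. It preserves the law of $W$ and does not affect $\cF_\eps$. It adds $-2g_z\psi((\cdot-z)/\eps)$ to $X_{0,1}$, where $\psi\ge0$ is a fixed nonzero smooth function supported in $B(0,1)$.

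For $j,l\in\{0,1\}$, let $W^{jl}$ be obtained from $W$ by flipping at all the $z_i$ if $j=1$, and at all the $z_i'$ if $l=1$. Let $F^{jl}$ be the corresponding quantum durations, and define
\[
\Theta(s)=\int\sum_{j,l}(-1)^{j+l}(F^{jl})^s\,d\Lambda_D .
\]
The integrand vanishes unless the loop meets both $\bigcup B_i$ and $\bigcup B_i'$, which forces $r\ge\eps/2$. By Lemma \ref{L:mom}, $\Theta$ is holomorphic for $\sigma<p_0$.

For $\sigma>1$, $\Theta$ is the alternating sum of the four functions $\cZ(W^{jl})$. The flips do not change $\cY$. By the identity theorem,
\[
\Theta=\sum_{j,l}(-1)^{j+l}G(W^{jl})\quad\text{in }B_*,\qquad\text{when all four $W^{jl}$ lie in $\cE$.}
\]
The pair $(\ind_\cE,G|_V)$ is a limit in probability of $\cF_\eps$-measurable variables. Each $W^{jl}$ has the law of $W$ and agrees with it on $\cF_\eps$. Hence $\ind_\cE(W^{jl})-\ind_\cE(W)$ and $\|G(W^{jl})-G(W)\|$ tend to $0$ in probability, and
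\begin{equation}\label{stable}
\Pb\big(\cE\cap\{\|\Theta\|\ge1\}\big)\longrightarrow0 .
\end{equation}

A loop with $r\le K\eps$ meets $B_i\cup B_i'$ for at most one $i$, and in that case it lies in $D$ if $\eps$ is small. We may thus write
\[
\Theta=\sum_{i=1}^N\Theta_i+\Theta_{\rm long}.
\]
Here $\Theta_i$ comes from the loops with $r\le K\eps$ that meet both $B_i$ and $B_i'$, and $\Theta_{\rm long}$ comes from the loops with $r>K\eps$. We need two estimates.

\begin{lemma}\label{L:long}
$\E\|\Theta_{\rm long}\|^2=o(v_\eps)$.
\end{lemma}

\begin{lemma}\label{L:short}
With $\Sigma=\sum_i\|\Theta_i\|^2$, we have $\lim_{c\to0}\limsup_{\eps\to0}\Pb(\Sigma<c\,v_\eps)=0$.
\end{lemma}

We grant these for the moment and finish the proof of Proposition \ref{P:nb}. Let $\tau_i$ be the sign of $g_{z_i}$. Let $\mathcal G\supset\cF_\eps$ be generated by $W-\sum g_{z_i}f_{z_i}$ and the $|g_{z_i}|$. The $\tau_i$ are independent fair signs, independent of $\mathcal G$.

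The flip at $z_i$ changes the sign of $\Theta_i$ and leaves the other $\Theta_{i'}$ unchanged. Given $\mathcal G$, the sum $\sum\Theta_i$ is therefore a Rademacher sum in a Hilbert space. Its norm has second moment $\Sigma$ and fourth moment at most $3\Sigma^2$. By the Paley--Zygmund inequality,
\[
\Pb\Big(\Big\|\sum\Theta_i\Big\|^2\ge\Sigma/2\ \Big|\ \mathcal G\Big)\ge\frac1{12}.
\]
The two lemmas show that $\sqrt{\Sigma/2}-\|\Theta_{\rm long}\|\to\infty$ in probability. Approximating $\cE$ by events of $\cF_\eps$, we obtain
\[
\liminf_{\eps\to0}\Pb\big(\cE\cap\{\|\Theta\|\ge1\}\big)\ge\Pb(\cE)/12 .
\]
This contradicts \eqref{stable}. \qed

\subsubsection*{Long loops}

We begin with the influence of one disc. Fix $z$, write $m=m_\eps(z)$, and let $a(\omega)=\int\ind_{B(z,\eps)}(\omega_t)F(dt)$. For $L\ge1/2$ set
\[
I_L(z,\sigma)=\int_{L\eps\le r\le1}a\,F^{\sigma-1}\,d\Lambda .
\]

\begin{lemma}\label{L:infl}
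Uniformly in $q\in[0,1]$, $L\ge1/2$ and $\sigma$ in compact subsets of $(0,1/2)$,
\[
\E\big[m^q\,(m^{-\sigma}I_L(z,\sigma))^2\big]\le C\eps^{\xi(q)}L^{-c_0(1-2\sigma)} .
\]
\end{lemma}

\begin{proof}
A loop with $r\ge\eps/2$ and $a>0$ has $|x-z|\le3r$. Let $\langle\cdot\rangle_r$ denote integration against
\[
r^{-2}\ind_{|x-z|\le3r}\,dx\otimes\nu\otimes\eps^{-\xi(q)}m^q\,d\Pb ,
\]
a measure whose total mass is bounded. By the Minkowski and Cauchy--Schwarz inequalities, it suffices to prove that
\begin{equation}\label{scale}
\big\langle(m^{-\sigma}aF^{\sigma-1})^2\big\rangle_r\le C(\eps/r)^{c_0(1-2\sigma)}
\end{equation}
and to integrate the square root against $dr/r$.

By \eqref{osc}, $\E[a|\cF_\eps]\le\eps^{-2}m\,e^{\Omega_\eps(z)}\int\ind_{B(z,\eps)}(\omega_t)dt$. The integral over $x$ of this Euclidean occupation time is $\pi\eps^2r^2T$. With \eqref{oscmom}, this gives $\langle a/m\rangle_r\le C$.

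Next, weighting by $m^{q+\eta}$ shifts $X_{\eps,1}(y)$ by $(q+\eta)\gamma\int_\eps^1k((y-z)/v)\,dv/v$. Our loops lie in $\overline B(z,4r)$. There the last integral is at least $\log(1/r)-C$, since $k\ge0$, $k(0)=1$ and $k$ is Lipschitz. So the shift multiplies $F$ by at least $c\,r^{-(q+\eta)\gamma^2}$. By Lemma \ref{L:mom},
\[
\big\langle(m/F)^\eta\big\rangle_r\le C\eps^{\xi(q+\eta)-\xi(q)}\,r^{\eta(q+\eta)\gamma^2+\xi(-\eta)}=C(\eps/r)^{\xi(q+\eta)-\xi(q)} .
\]

Put $u=(2\sigma+\eta)/(1+\eta)<1$. Since $a\le F$,
\[
(m^{-\sigma}aF^{\sigma-1})^2\le(a/m)^u(m/F)^{\eta(1-u)} .
\]
H\"older's inequality and \eqref{eta} now give \eqref{scale}, because $(1+\eta)(1-u)=1-2\sigma$.
\end{proof}

To apply this lemma, note that for $0<\sigma<1$ and $t\ge t'>0$,
\[
|t^s-t'^s|\le\frac{|s|}\sigma(t^\sigma-t'^\sigma)\le\frac{|s|}\sigma(t-t')\,t^{\sigma-1}.
\]
Let $F^*,a^*$ be the values of $F,a$ after the flip at $z$. Then $F-F^*=a-a^*$, and so
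\begin{equation}\label{flip}
|F^s-(F^*)^s|\le\frac{|s|}\sigma\big(aF^{\sigma-1}+a^*(F^*)^{\sigma-1}\big).
\end{equation}

\begin{proof}[Proof of Lemma \ref{L:long}]
Reversing all the $\tau_i$ changes the sign of $\Theta_{\rm long}$, so its mean given $\mathcal G$ is zero. The change in $\Theta_{\rm long}(s)$ under the flip at $z_i$ is a signed sum of four variables. Each is distributed as $\int_{r>K\eps}(F^s-(F^*)^s)\,d\Lambda_D$. Apply the Efron--Stein inequality in the signs, then \eqref{flip}, then Lemma \ref{L:infl} with $q=2\sigma$. For $s\in V$ we get
\[
\E|\Theta_{\rm long}(s)|^2\le C\sum_i\E\big[I_K(z_i,\sigma)^2\big]\le CN\eps^{\xi(2\sigma_-)+\kappa c_0(1-2\sigma_+)} .
\]
This is $o(v_\eps)$ by \eqref{param}.
\end{proof}

\subsubsection*{Short loops}

\begin{proof}[Proof of Lemma \ref{L:short}]
Put $q=2\sigma_+$, $m_i=m_\eps(z_i)$ and $\theta_i(s)=m_i^{-s}\Theta_i(s)$. Let $\Pb_i$ be the probability measure with density proportional to $m_i^q$. Fix an open rectangle $U\Subset\{0<\sigma<1/2\}$ containing $\overline V$ and the real point $\sigma_0$. Call $i$ \emph{good} if
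\[
m_i\le1,\qquad\|\theta_i\|_{L^2(U)}\le L,\qquad|\theta_i(\sigma_0)|\ge1/L .
\]
By Montel's theorem and the identity theorem, the last two conditions imply $\|\theta_i\|^2\ge c(L)>0$. Therefore
\begin{equation}\label{good}
\Sigma\ge c(L)\sum_{i\text{ good}}m_i^q .
\end{equation}

We claim that $\limsup_{\eps\to0}\max_i\Pb_i(i\text{ is not good})\to0$ as $L\to\infty$. We check the three conditions in turn.

First, Markov's inequality for $m_i^\eta$ and \eqref{eta} give $\Pb_i(m_i>1)\le C\eps^{c_0}$.

Second, \eqref{flip} bounds $|\Theta_i(s)|$ by $C$ times the sum of the values of $I_{1/2}(z_i,\sigma)$ at the four $W^{jl}$. The flips preserve $m_i$ and $\Pb_i$. So Lemma \ref{L:infl} bounds the $\Pb_i$-mean of $\|\theta_i\|^2_{L^2(U)}$.

Third, for a loop contributing to $\Theta_i$, write $F^{jl}=F_\circ+a_j+a'_l$. Here $a_j$ and $a_l'$ are the quantum times spent in $B_i$ and $B_i'$. Then
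\[
\sum_{j,l}(-1)^{j+l}(F^{jl})^{\sigma_0}=\sigma_0(\sigma_0-1)\int_{a_1}^{a_0}\!\!\int_{a_1'}^{a_0'}(F_\circ+t+t')^{\sigma_0-2}\,dt'\,dt .
\]
Since $\psi\ge0$, we have $g_{z_i}(a_0-a_1)\ge0$ and $g_{z_i'}(a'_0-a'_1)\ge0$ for every loop. There is thus no cancellation between loops, and we may keep only those with $r\le5\eps$:
\[
|\Theta_i(\sigma_0)|\ge\sigma_0(1-\sigma_0)\int_{r\le5\eps}|a_0-a_1|\,|a_0'-a_1'|\,\big(\max_{j,l}F^{jl}\big)^{\sigma_0-2}\,d\Lambda .
\]
These loops lie in $B(z_i,12\eps)$. Replacing $\rho_\eps$ there by $\rho_\eps(z_i)$ and using \eqref{osc}, we get
\[
|\theta_i(\sigma_0)|\ge e^{-48\,\Omega_\eps(z_i)}\,\Xi_i .
\]
The variable $\Xi_i$ is independent of $\cF_\eps$. By scaling, its law depends on neither $i$ nor $\eps$.

Moreover $\Xi_i>0$ almost surely. Indeed, a set of loops of positive measure enters both open sets where the two translates of $\psi$ are positive. For almost every such loop, the quantum time in each set has positive mean. It is then almost surely positive by Kolmogorov's zero-one law. Finally, $\Omega_\eps(z_i)$ is tight under $\Pb_i$ by \eqref{oscmom}. This proves the claim.

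The claim says that $v_\eps^{-1}\E\sum_{i\text{ not good}}m_i^q$ is small for large $L$ and small $\eps$. In view of \eqref{good}, it remains to bound $v_\eps^{-1}\sum_im_i^q$ from below in probability.

Write $\eps=2^{-n}$. Let $\ell$ be the uniform probability measure on $\{z_i\}$, and use the notation of \eqref{incr} with $\gamma'=q\gamma$. Then $v_\eps^{-1}\sum m_i^q\ge c\,\ell_n$. For $j\le n$, squares of side $2^{-j}$ have $\ell(Q)\le C4^{-j(1-\kappa)}$. Choose $p\in(1,2]$ with $\gamma^2p<4-4\kappa$. By \eqref{incr},
\[
\|\ell_n-\ell_j\|_{L^p(\Pb)}\le C2^{-cj}.
\]
For fixed $j$, the Riemann sum $\ell_j$ converges as $n\to\infty$ to the average of its integrand over $S_0$. By \eqref{incr} again, these averages converge in $L^p$ as $j\to\infty$. The limit has mean one, and it is almost surely positive by the zero-one law. Thus $\ell_n$ converges in probability to an almost surely positive variable, which finishes the proof.
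\end{proof}

\appendix
\section{The zero boundary field}

Let now $h^0$ be the zero boundary field in $D$. In order to compare fields, we define $M$ and $F$ from circle averages, as limits of $\eps^{\gamma^2/2}e^{\gamma h_\eps}$. By \cite{B17} these limits exist in $L^1$, both for Lebesgue measure and for Brownian occupation measures. Taking conditional expectations identifies them with the martingale limits, up to one deterministic constant factor.

The mean density of $M$ is $r_D^{\gamma^2/2}$, where the conformal radius $r_D$ is comparable to $d$. The covariance of $h^0$ is at most that of $X_{0,1}$ plus a constant. By Kahane's inequality, $\E\cZ(s)<\infty$ for $1<s<p_0$. Expand $h^0$ in an orthonormal basis of $H^1_0(D)$ made of test functions, and condition $M$ on the first $n$ coefficients. The proof of Proposition \ref{P:loop} applies to this martingale. Its densities $\rho$ vanish on $\partial D$, so one first uses $\rho+\delta$ and lets $\delta\to0$. Hence \eqref{Z} holds.

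\subsubsection*{Continuation}

Partition $D$ into dyadic Whitney squares $Q$, with centres $z_Q$ and sides $d_Q$ satisfying $10d_Q\le d(z_Q)\le Cd_Q$. At most $C2^n$ of them have side $2^{-n}$.

Consider first the loops rooted in some $Q$ with $r>d_Q$. For given $r$, their roots fill an area at most $Cr$, and $\E F\le Cr^{2+\gamma^2/2}T$. By Jensen's inequality, their contribution to $\cZ(1/2)$ has mean at most $C\int_0^1r^{\gamma^2/4-1}dr<\infty$. Their contribution also converges for $1<\sigma<p_0$, so it is holomorphic in $\cS$.

The loops rooted in $Q$ with $r\le d_Q$ contribute
\[
d_Q^{(2+\gamma^2/2)s}\,\cZ_\square(s;h_Q),\qquad h_Q=h^0(z_Q+d_Q\,\cdot).
\]
Here $\cZ_\square(s;\cdot)$ is the integral of $F^s$ over the loops with $x\in[-\frac12,\frac12]^2$ and $r\le1$. It depends only on the field in $B(0,2)$.

Fix a compact subset of $\cS$. Let $\mathcal N$ be the supremum on it of $|(s-1)\cZ_\square|$, with $\mathcal N=\infty$ if this function has no holomorphic continuation to $\cS$. Section \ref{s:cont} applies to $\cZ_\square$, with no indicator and with $w_\eps=1$. Since $\|Y\|_{C^1(B(0,3))}$ has Gaussian tails, the bound following \eqref{series} gives $\E\mathcal N(h)<\infty$ for $h=X_{0,1}+Y$.

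By the Markov property, we can couple the fields so that $h=h_Q+g+b$ in the rescaled domain. Here $g$ is harmonic and independent of $h_Q$, $g(0)=0$, and $b$ is a random constant. The variance of $b$ is bounded uniformly in $Q$, because $b$ is the difference of the unit circle averages of $h$ and $h_Q$. H\"older's inequality gives $\E\mathcal N(h_Q+g)^{\alpha'}\le C$ for every $\alpha'<1$.

Let $\chi$ be a cutoff equal to $1$ on $B(0,2)$ and supported in $B(0,3)$. On $B(0,3)$, the values of $g$ and $\nabla g$ are integrals of $g$ against smooth test functions of mean zero that do not depend on $Q$. Their variances are at most those of the same integrals of $h$. Hence $\E\int|\nabla(\chi g)|^2\le C$.

By Markov's inequality, there is a deterministic $g$ for which
\[
\E\mathcal N(h_Q+\chi g)^{\alpha'}\le C\qquad\text{and}\qquad\int|\nabla(\chi g)|^2\le C .
\]
The Cameron--Martin theorem and H\"older's inequality now give $\sup_Q\E\mathcal N(h_Q)^\alpha<\infty$ for every $\alpha<1$. If $\alpha(1+\gamma^2/4)>1$, then
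\[
\E\Big(\sum_Qd_Q^{1+\gamma^2/4}\mathcal N(h_Q)\Big)^\alpha\le C\sum_Qd_Q^{\alpha(1+\gamma^2/4)}<\infty .
\]
So the sum of the contributions of the squares, multiplied by $s-1$, converges locally uniformly in $\cS$. The residues add up to $c_\gamma\sum_QM(Q)=c_\gamma M(D)$. This proves Theorem \ref{T}(i).

\subsubsection*{Natural boundary}

Take discs $B^-\Subset B\Subset B^+\Subset D$, and split
\[
\cZ=\cZ_B+\cY+\mathcal H .
\]
Here $\cZ_B$ counts the loops contained in $B$, $\mathcal H$ counts those which meet $B^-$ and leave $B$, and $\cY$ counts the others. The loops in $\mathcal H$ have finite total mass, so $\mathcal H$ is holomorphic for $0<\sigma<p_0$. The function $\cY$ depends only on the field outside $B^-$.

On $B^+$, the law of $h^0$ is equivalent to that of $X_{0,1}+Y$ plus an independent standard Gaussian constant. By the Markov property, the conditional law of the rest of $h^0$ depends only on the field in $B^+\setminus B^-$. We may therefore change to an equivalent law, under which the field has this form in $B^+$ and is extended using independent randomness.

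Condition on that randomness, on $Y$ and on the constant. By (i) for $\cZ$ and $\cZ_B$, the function $\cY$ continues to $\{1/2<\sigma<1\}$. Proposition \ref{P:nb}, with domain $B$ and a square $S_0\subset B^-$, shows that $\sigma=1/2$ is a natural boundary for $\cZ_B+\cY$. It is then one for $\cZ$ as well, and Theorem \ref{T} is proved. \qed

{\small
\begin{thebibliography}{99}
\bibitem{AK} S. Andres, N. Kajino, Continuity and estimates of the Liouville heat kernel with applications to spectral dimensions, \emph{Probab. Theory Related Fields} 166 (2016).
\bibitem{APPS} M. Ang, M. Park, J. Pfeffer, S. Sheffield, Brownian loops and the central charge of a Liouville random surface, \emph{Ann. Probab.} 50 (2022).
\bibitem{vBE} B. von Bahr, C.-G. Esseen, Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$, \emph{Ann. Math. Statist.} 36 (1965).
\bibitem{B15} N. Berestycki, Diffusion in planar Liouville quantum gravity, \emph{Ann. Inst. H. Poincar\'e Probab.} 51 (2015).
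\bibitem{B17} N. Berestycki, An elementary approach to Gaussian multiplicative chaos, \emph{Electron. Commun. Probab.} 22 (2017).
\bibitem{B25} N. Berestycki, On the spectral geometry of Liouville quantum gravity, arXiv:2512.02538.
\bibitem{BGRV} N. Berestycki, C. Garban, R. Rhodes, V. Vargas, KPZ formula derived from Liouville heat kernel, \emph{J. London Math. Soc.} 94 (2016).
\bibitem{BW} N. Berestycki, M. D. Wong, Weyl's law in Liouville quantum gravity, arXiv:2307.05407.
\bibitem{CCH} P. Charmoy, D. Croydon, B. Hambly, Central limit theorems for the spectra of classes of random fractals, \emph{Trans. Amer. Math. Soc.} 369 (2017).
\bibitem{Det} \emph{Determinant weighting of a Liouville quantum disk}, arXiv:2612.46873.
\bibitem{GRV} C. Garban, R. Rhodes, V. Vargas, Liouville Brownian motion, \emph{Ann. Probab.} 44 (2016).
\bibitem{GRV2} C. Garban, R. Rhodes, V. Vargas, On the heat kernel and the Dirichlet form of Liouville Brownian motion, \emph{Electron. J. Probab.} 19 (2014).
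\bibitem{HL} B. Hambly, M. Lapidus, Random fractal strings: their zeta functions, complex dimensions and spectral asymptotics, \emph{Trans. Amer. Math. Soc.} 358 (2006).
\bibitem{Kah} J.-P. Kahane, Sur le chaos multiplicatif, \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).
\bibitem{KahB} J.-P. Kahane, \emph{Some random series of functions}, 2nd ed., Cambridge University Press, 1985.
\bibitem{LW} G. Lawler, W. Werner, The Brownian loop soup, \emph{Probab. Theory Related Fields} 128 (2004).
\bibitem{MRVZ} P. Maillard, R. Rhodes, V. Vargas, O. Zeitouni, Liouville heat kernel: regularity and bounds, \emph{Ann. Inst. H. Poincar\'e Probab.} 52 (2016).
\bibitem{MP} S. Minakshisundaram, \AA. Pleijel, Some properties of the eigenfunctions of the Laplace operator on Riemannian manifolds, \emph{Canad. J. Math.} 1 (1949).
\bibitem{Pol} A. Polyakov, Quantum geometry of bosonic strings, \emph{Phys. Lett. B} 103 (1981).
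\bibitem{RS} D. Ray, I. Singer, $R$-torsion and the Laplacian on Riemannian manifolds, \emph{Adv. Math.} 7 (1971).
\bibitem{RV} R. Rhodes, V. Vargas, Spectral dimension of Liouville quantum gravity, \emph{Ann. Henri Poincar\'e} 15 (2014).
\end{thebibliography}}

\end{document}
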